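# The cubic nonlinear Schrödinger equation in the full space with invariant $\Phi^4_3$ measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the renormalized defocusing cubic Schrödinger equation on $\mathbb R^3$ whose law at every time is a complex $\Phi^4_3$ measure. The result covers every coupling constant, every mass parameter and every infinite volume limit of the periodic Gibbs measures. The solutions do not decay at infinity, and their nonlinear term is obtained only after integration in time. The proof rests on smooth spectral truncations, a variational estimate per unit volume, and a normal form with bounded derivatives. In the limit, we treat the integrated nonlinearity as a separate unknown and identify it by means of the invariance of the measure.

## 1. Introduction

We consider the renormalized nonlinear Schrödinger equation (NLS)
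$$
i\partial_tu=Au+\lambda|u|^2u-\infty\cdot u,\qquad (t,x)\in\mathbb R\times\mathbb R^3, \tag{1.1}
$$
where $A=1-\Delta$ and $\lambda>0$, with initial data distributed according to its Gibbs measure.

To give a meaning to the nonlinearity, fix $b\in\mathbb R$ and a smooth nonincreasing function $s$ with $s=1$ on $[0,1]$ and $s=0$ on $[4,\infty)$. For $\rho\ge1$ let $S_\rho=s(-\Delta/\rho^2)$, with symbol $s_\rho$. For dyadic $K$ put
$$
\sigma_K^\infty=\int\frac{s_K(k)^2}{\langle k\rangle^{2}}\frac{dk}{(2\pi)^3},\qquad
b_K^\infty=b+2\iint\frac{s_K(k)s_K(l)s_K(k+l)}{\langle k\rangle^2\langle l\rangle^2\langle k+l\rangle^2}\frac{dk\,dl}{(2\pi)^6},
$$
$$
F_K^\infty(u)=\lambda\big(|S_Ku|^2-2\sigma_K^\infty\big)S_Ku+\lambda^2b_K^\infty S_Ku .
$$
Section 2 defines a weighted Besov space $\mathcal X$ and the Gibbs measures $\mu_{N,L}$ with frequency cutoff $N$ and period $2\pi L$. A *$\Phi^4_3$ measure on $\mathbb R^3$* is a weak limit in $\mathcal X$ of a sequence $\mu_{N_j,L_j}$ with $N_j,L_j\to\infty$. Our main result is the following.

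**Theorem 1.1.** *Let $\lambda>0$ and $b\in\mathbb R$. The family $(\mu_{N,L})$ is tight in $\mathcal X$. For every $\Phi^4_3$ measure $\mu$ on $\mathbb R^3$ there are processes $v,\Gamma$ with paths in $C(\mathbb R;\mathcal X)$ and the following properties.*

*a) The law of $v$ is invariant under translations in time and space, and $v(t)$ has law $\mu$ for all $t$.*

*b) There is an absolute constant $\delta_0>0$ such that for all $T>0$*
$$
\mathbb E\sup_{|t|\le T}\Big\|\int_0^tF_K^\infty(v(r))\,dr-\Gamma(t)\Big\|_{\mathcal X}\lesssim_TK^{-\delta_0}.
$$

*c) Almost surely, for all $t\in\mathbb R$, the following identity holds in $\mathcal S'(\mathbb R^3)$:*
$$
v(t)=v(0)-i\int_0^tAv(r)\,dr-i\lim_{K\to\infty}\int_0^tF^\infty_K(v(r))\,dr .
$$

*d) $\mathbb E|S_Kv(t,x)|^2/\sigma_K^\infty\to1$ as $K\to\infty$.*

*In particular, (1.1) has a global solution in the sense of c) for $\mu$-almost every initial value.*

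We assume neither weak coupling, nor decay of correlations, nor uniqueness of $\mu$. Part d) says that the solution is as singular as the free field. The theorem is an existence result: we do not prove that solutions are unique or that they form a flow.

Our smooth truncation follows, and our limit procedure resembles, Hornung's construction [H] of martingale solutions in unbounded domains, which builds on [BHW]. There, the equation is truncated by smooth spectral multipliers, which are uniformly bounded in $L^p$. The nonlinearity is carried through the compactness argument as a separate component. Its limit is identified at the end by a conservation law, which compensates for the missing compactness. Our solutions have infinite mass, so the invariance of the Gibbs measure takes the place of mass conservation.

Let us describe the two difficulties. First, the truncated nonlinearity is unbounded in $L^2(\mu_{N,L})$, even against smooth test functions (Remark 3.3). We therefore work with its time integral. We average the contribution of frequency $K$ along the linear flow, over a time slightly longer than $K^{-2}$. The resulting normal form produces quintic terms, whose mean cancels the increment of the logarithmic counterterm. These terms contain the nonlinearity at all higher frequencies, and the estimates close only when all scales are treated together.

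Second, all bounds must be uniform in the volume. The variational method gives us quadratic and quartic bounds per unit volume. These averaged norms admit no Sobolev embedding and do not control quintic terms. We therefore cut off large values of the field pointwise inside the normal form.

We now place Theorem 1.1 in the literature. On tori, invariance of the Gibbs measure for the NLS is due to Bourgain [B1, B2] in dimension one and for the cubic equation in dimension two. Deng, Nahmod and Yue treated higher powers in dimension two [DNY1] and Hartree nonlinearities in dimension three [DNY2]. The cubic equation in dimension three is probabilistically critical [DNY3]. Its invariance problem is stated as open in [BDNY], where the wave equation is solved.

In infinite volume, there are results on the line by Bourgain [B3], Cacciafesta and de Suzzoni [CdS], and Bringmann and Staffilani [BS]. The closest result is that of Barashkov and Laarne [BL], who obtain invariant weak solutions of the cubic NLS on $\mathbb R^2$. Their argument, like [BTT, OT], follows the compactness method of Albeverio and Cruzeiro [AC] and needs the nonlinearity at fixed times. We know of no earlier construction of Gibbs dynamics for (1.1) on $\mathbb R^3$.

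Several further ideas are borrowed. Section 3 adapts the variational method of Barashkov and Gubinelli [BG] to complex fields and to estimates per unit volume; see [FO, GH] for other constructions of $\Phi^4_3$ on $\mathbb R^3$. Normal forms for dispersive equations go back to Shatah [S]. Nonlinearities defined only after time integration appear in the work of Christ [C] and of Gonçalves and Jara [GJ].

Section 2 contains the setting and the Gaussian estimates. Section 3 gives uniform bounds for the Gibbs measures, and Section 4 controls time integrals of the nonlinearity. Theorem 1.1 is proved in Section 5.

### Notational remarks

- The letters $J,K,M,N$ denote elements of $\{1,2,4,\dots\}$, and $\langle k\rangle=(1+|k|^2)^{1/2}$.
- Implicit constants may depend on $\lambda,b,s$, on Lebesgue exponents and on $\varepsilon$. They never depend on $L$ or on frequency scales.
- The number $\varepsilon>0$ is arbitrarily small and may change from line to line.
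- A function has *frequency* $\lesssim K$ if its Fourier transform is supported in $\{|k|\lesssim K\}$. Derivatives of nonlinear maps are taken over $\mathbb R$.

## 2. The setting

Let $L\in\mathbb N$ and $\Lambda=(\mathbb R/2\pi L\mathbb Z)^3$. We identify functions on $\Lambda$ with periodic functions on $\mathbb R^3$. Write $e_k(x)=e^{ik\cdot x}$ and $\int_k=|\Lambda|^{-1}\sum_{k\in L^{-1}\mathbb Z^3}$, so that $f=\int_k\hat f(k)e_k$. The notation $\int_{k_1-k_2+k_3=n}$ means integration over $k_1$ and $k_3$.

Let $\mathsf C=S_NA^{-1}$, with symbol $c(k)=s_N(k)\langle k\rangle^{-2}$ and finite dimensional range $H_N$. Let $\gamma$ be the circular complex Gaussian measure on $H_N$ with covariance $\mathsf C$. We define
$$
\sigma_K=\int_ks_K^2c,\qquad b_K=b+2\int_{k_1-k_2+k_3=0}\ \prod_{i=1}^3(s_Kc)(k_i),
$$
$$
\mathcal W^K(w)=(|S_Kw|^2-2\sigma_K)S_Kw,\qquad F_K=\lambda\mathcal W^K+\lambda^2b_KS_K,\qquad D_K=F_{2K}-F_K .
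$$
For fixed $K$, we have $\sigma_K\to\sigma_K^\infty$ and $b_K\to b_K^\infty$ as $N,L\to\infty$. The operator $S_{2N}$ is the identity on $H_N$, and we write $\sigma_*,b_*,F$ for the quantities with $K=2N$. Put
$$
V(w)=\int_\Lambda\Big(\frac\lambda2|w|^4+(\lambda^2b_*-2\lambda\sigma_*)|w|^2\Big)dx,\qquad d\mu_{N,L}=\frac{e^{-V}d\gamma}{\int e^{-V}d\gamma}.
$$
The truncated equation is
$$
i\partial_tu=Au+S_NF(u),\qquad u(t)\in H_N. \tag{2.1}
$$
It has the form $i\partial_tu=S_N\,\partial\mathcal H/\partial\bar u$ with $\mathcal H(u)=(\mathsf C^{-1}u,u)_{L^2(\Lambda)}+V(u)$. It therefore preserves Lebesgue measure and the coercive function $\mathcal H$. Its flow is global, preserves $\mu_{N,L}$ and commutes with translations.

For $m\in\{5,6\}$, let $\mathcal X_m$ be the separable Banach space of tempered distributions with finite norm
$$
\|f\|_{\mathcal X_m}=\sum_JJ^{-m}\int_{\mathbb R^3}\langle x\rangle^{-m}|S_Jf(x)|\,dx .
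$$
We put $\mathcal X=\mathcal X_6$. The embedding $\mathcal X_5\hookrightarrow\mathcal X$ is compact. Indeed, large $J$ and large $|x|$ contribute uniformly little, and the Arzelà–Ascoli theorem applies to the rest.

Random fields on $\Lambda$ are measured per unit volume:
$$
\|f\|_p^p=\frac1{|\Lambda|}\,\mathbb E\int_\Lambda|f|^p,\qquad\langle f,g\rangle=\frac1{|\Lambda|}\operatorname{Re}\mathbb E\int_\Lambda f\bar g .
$$
For $1\le p\le\infty$, the norm of a Fourier multiplier is at most the $L^1(\mathbb R^3)$ norm of its kernel. In particular, the $S_\rho$ are uniformly bounded. Let $U_r=e^{-irA}$. By scaling and the Cauchy–Schwarz inequality, the kernel $\mathsf k$ of $S_KU_r$ satisfies
$$
\int_{\mathbb R^3}|x|^\alpha|\mathsf k(x)|\,dx\lesssim_\alpha K^{-\alpha}(1+|r|K^2)^{\alpha+2},\qquad\alpha\in\mathbb N_0. \tag{2.2}
$$
We also use the projections $\Pi_K$ onto $\{|k|_\infty\le K\}$, with $\Pi_\rho=0$ for $\rho<1$, and $\Delta_K=\Pi_K-\Pi_{K/2}$. By the theorem of M. Riesz, they are uniformly bounded for $1<p<\infty$.

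We reveal the Gaussian field one block at a time. Let $W$ be a standard complex cylindrical Brownian motion on $L^2(\Lambda)$. For $K\le2N$ and $t\in\mathcal I_K=[\log_2K,\log_2K+1)$, let $\dot{\mathsf C}_t=\Delta_K\mathsf C$. Put
$$
X_t=\int_0^t\dot{\mathsf C}_r^{1/2}dW_r,\qquad t_*=\log_2(4N),\qquad X=X_{t_*}.
$$
Then $X$ has law $\gamma$. The covariance kernel $G_t$ of $X_t$ is real and even. We need the martingales $\mathcal W_t,\mathcal Q_t$ and the field $\mathbb Y$ given by
$$
\mathcal W_t=\,:\!|X_t|^2X_t\!:\,,\qquad\mathcal Q_th=2:\!|X_t|^2\!:h+X_t^2\bar h,\qquad\mathbb Y=\int_0^{t_*}\dot{\mathsf C}_t\mathcal W_t\,dt .
$$
The operator $\mathcal Q_t$ is symmetric for $\langle\cdot,\cdot\rangle$.

A *leg* is a field $a(D)X_t$ with deterministic $|a|\le1$, or its conjugate. For a translation covariant polynomial $\Psi$ in the legs, we call $\varrho_\Psi(n)=|\Lambda|^{-1}\mathbb E|\hat\Psi(n)|^2$ its *density*. By hypercontractivity [J],
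$$
\|a(D)\Psi\|_p^2\lesssim\int_n|a(n)|^2\varrho_\Psi(n),\qquad p<\infty .
$$
A Wick polynomial of order $j$ with kernel $h$ has density at most $j!\int_{k_1+\dots+k_j=n}|h|^2\prod\langle k_i\rangle^{-2}$. Hence Wick products of one, two and three legs of frequency $\lesssim M$ have densities bounded by constant multiples of
$$
\gamma_1(n)=\langle n\rangle^{-2},\qquad\gamma_2(n)=\langle n\rangle^{-1},\qquad\gamma_3(n)=\log(2+M/\langle n\rangle).
$$
With $q_t=2\,|\!:\!|X_t|^2\!:\!|+|X_t|^2$ and $t\in\overline{\mathcal I_K}$, this gives
$$
\|\Pi_KX\|_p\lesssim K^{1/2},\qquad\|q_t\|_p\lesssim K,\qquad\|\Delta_K\mathbb Y\|_p\lesssim K^{-1/2}. \tag{2.3}
$$

**Lemma 2.1.** *Let $K\lesssim M$ and $j,j'\le3$. Let $P$ be a Wick product of $j$ legs of frequency $\lesssim K$, and $P'$ one of $j'$ legs of frequency $\lesssim M$. Put $\Psi=a(D)P\cdot a'(D)P'$ with $|a|,|a'|\le1$.*

*a) If $j+j'=4$, then $\Psi-\mathbb E\Psi$ has density $\lesssim K\log(2M)+K^2\langle n\rangle^{-1}$.*

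*b) If $j+j'=5$, the first chaos component of $\Psi$ has density $\lesssim K^4\langle n\rangle^{-2}$. The sum of the other components has density $\lesssim K^2\log(2M)$.*

*Proof.* We expand by Wick's theorem. The term without contractions has density
$$
\lesssim\int_{|k|\lesssim K}\gamma_j(k)\gamma_{j'}(n-k)\lesssim K^{j+j'-3}\log(2M).
$$
Each contraction costs at most $\int_{|l|\lesssim K}\langle l\rangle^{-2}\lesssim K$ in the kernel. A nonconstant term with $m\ge1$ contractions therefore has density $\lesssim K^{2m}\gamma_{j+j'-2m}(n)$. ∎

In particular, let $x$ be a leg of frequency $\lesssim K$ and let $y$ be $a(D)\Delta_K\mathbb Y$ with $|a|\le1$, or its conjugate. Then $\mathbb Exy=0$ and
$$
\varrho_{xy}(n)\lesssim K^{-2+\varepsilon}\langle n\rangle^{-1}\mathbf 1_{|n|\lesssim K}. \tag{2.4}
$$

**Lemma 2.2.** *Let $(c',c'')$ be either $(\mathbf 1_{|k|_\infty\le K}\,c,\ \mathbf 1_{|k|_\infty\le K/2}\,c)$ with $2\le K\le2N$, or $(s_{2K}c,s_Kc)$ with $K\le N$. Then $\beta=2(c'*c'*c'-c''*c''*c'')$ satisfies*
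$$
0\le\beta\lesssim1,\qquad|\beta(n)-\beta(0)|\lesssim|n|/K .
$$

*Proof.* We have $\beta=2(c'-c'')*\phi$, where $\phi=c'*c'+c'*c''+c''*c''\lesssim\langle\cdot\rangle^{-1}$ is supported in $\{|k|\lesssim K\}$. The function $c'-c''$ is $O(K^{-2})$ and is supported in $\{|k|\ge K/2\}$. This gives the first bound, and the second one for $|n|\ge K/4$.

For $|n|<K/4$, only values $\phi\lesssim K^{-1}$ occur. Moreover, translation by $n$ changes $c'-c''$ by $O(|n|)$ in $L^1$. To see this, note that its gradient is $O(K^{-3})$, and that its jumps affect a set of measure $O(K^2|n|)$. ∎

The next lemma replaces Hilbert–Schmidt estimates, which would lose a power of the volume.

**Lemma 2.3.** *Let $\mathcal T_0$ be an integral, with total weight $\lesssim1$, of compositions of boundedly many factors of the following kinds, at least one being of the third kind:*

- *complex conjugation;*
- *multiplication by a translation covariant polynomial $\Psi$ of bounded degree in the legs, with $\|\Psi\|_2\lesssim M^C$;*
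- *a smooth compactly supported multiplier whose kernel satisfies $\int\langle x\rangle^\alpha|\mathsf k|\lesssim_\alpha M^C$ for all $\alpha$, with $C$ independent of $\alpha$.*

*Let $\mathcal T=\mathcal T_0$ or $\mathcal T=\mathcal T_0-\mathbb E\mathcal T_0$. Then every random field $f$ satisfies*
$$
\|\mathcal Tf\|_1\lesssim\big(M^\varepsilon[\mathcal T]+M^{-10}\big)\|f\|_2,\qquad[\mathcal T]^2=\sum_{\zeta\in\{1,i\}}\int_k\mathbb E|\mathcal T(\zeta e_k)(0)|^2 .
$$

*Proof.* Write $\mathcal Tf(x)=\int_\Lambda\big(\mathsf t_1(x,y)f(y)+\mathsf t_2(x,y)\bar f(y)\big)dy$. By stationarity, $\sum_i\|\mathsf t_i(x,y)\|_{L^2(\mathbb P)}$ is a function $\vartheta(x-y)$. The Cauchy–Schwarz inequality in probability gives $\|\mathcal Tf\|_1\le\|f\|_2\int_\Lambda\vartheta$, and Plancherel's theorem gives $\int_\Lambda\vartheta^2\lesssim[\mathcal T]^2$.

By Hölder's inequality, $\vartheta$ is dominated by a fixed power of $M$ times an integral of convolutions of the periodized absolute kernels. Its integral outside the ball of radius $M^\varepsilon$ is therefore $O(M^{-10})$. Inside this ball we apply the Cauchy–Schwarz inequality. ∎

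## 3. Uniform estimates for the truncated Gibbs measures

**Proposition 3.1.** *On a suitable probability space there are a Brownian motion $W$ and an $H_N$-valued random variable $Z$ such that $u=X-\lambda\mathbb Y+Z$ has law $\mu_{N,L}$ and*
$$
\|Z\|_4+\sup_KK\|\Delta_KZ\|_2\lesssim1 .
$$

*Proof.* A *drift* is a progressively measurable, square integrable process $\dot I$ with $\dot I_t\in\Delta_KH_N$ for $t\in\mathcal I_K$. Put $I=\int_0^{t_*}\dot I_t\,dt$ and
$$
\mathcal J(\dot I)=|\Lambda|^{-1}\,\mathbb EV(X+I)+\int_0^{t_*}\|\mathsf C^{-1/2}\dot I_t\|_2^2\,dt .
$$
We use Föllmer's entropy formula [Le, Proposition 1 and Theorem 2], which gives the following form of the Boué–Dupuis principle [BD]. Every drift satisfies $\mathcal J(\dot I)\ge-|\Lambda|^{-1}\log\int e^{-V}d\gamma$. On some filtered probability space there is a drift for which equality holds and $X+I$ has law $\mu_{N,L}$. For this drift, $\|I\|_4<\infty$.

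*Step 1. An identity.* Let $\dot I$ be any drift with $\|I\|_4<\infty$. Expanding $V$ gives
$$
\begin{aligned}
|\Lambda|^{-1}\mathbb E\big(V(X+I)-V(X)\big)={}&2\lambda\langle\mathcal W_{t_*},I\rangle+\lambda\langle\mathcal Q_{t_*}I,I\rangle+2\lambda\langle X,|I|^2I\rangle\\&+\tfrac\lambda2\|I\|_4^4+\lambda^2b_*\big(2\langle X,I\rangle+\|I\|_2^2\big).
\end{aligned}
$$
For $t\in\mathcal I_K$ put $I_t^\flat=\Pi_{K/2}I$. This process is adapted. Let $\mathcal Q_{[K]}$ denote $\mathcal Q_t$ at the right endpoint of $\mathcal I_K$. By the martingale property,
$$
2\langle\mathcal W_{t_*},I\rangle+\langle\mathcal Q_{t_*}I,I\rangle=2\int\langle\mathcal W_t+\mathcal Q_tI_t^\flat,\dot I_t\rangle\,dt+\sum_K\langle\mathcal Q_{[K]}\Delta_KI,\Delta_KI\rangle .
$$
We complete the square by setting
$$
\xi_t=\dot I_t+\lambda\dot{\mathsf C}_t(\mathcal W_t+\mathcal Q_tI_t^\flat),\qquad Z=I+\lambda\mathbb Y=\int\big(\xi_t-\lambda\dot{\mathsf C}_t\mathcal Q_tI_t^\flat\big)dt .
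$$
Let $\beta_K$ be the Fourier transform of the increment of $2G_t^3$ over $\mathcal I_K$. Then $b_*=b+\sum_K\beta_K(0)$ and $\beta_1\lesssim1$, and Lemma 2.2 applies to $\beta_K$ for $K\ge2$. Define
$$
\mathcal D=\int\|\mathsf C^{-1/2}\xi_t\|_2^2\,dt+\tfrac\lambda2\|I\|_4^4,\qquad
\Xi=b_*X-\sum_K\int_{\mathcal I_K}\Pi_{K/2}\mathcal Q_t\dot{\mathsf C}_t\mathcal W_t\,dt,
$$
$$
\mathcal B_K=\beta_K(0)\|I\|_2^2-\int_{\mathcal I_K}\langle\dot{\mathsf C}_t\mathcal Q_tI_t^\flat,\mathcal Q_tI_t^\flat\rangle\,dt .
$$
We obtain $\mathcal J=\mathfrak c+\mathcal D+\mathcal R$. Here $\mathfrak c$ is a finite constant that depends on $N$ and $L$ but not on the drift, and
$$
\begin{aligned}
\mathcal R={}&2\lambda^2\langle\Xi,Z\rangle+\lambda\sum_K\langle\mathcal Q_{[K]}\Delta_KZ,\Delta_K(Z-2\lambda\mathbb Y)\rangle\\
&+2\lambda\langle X,|I|^2I\rangle+\lambda^2b\|I\|_2^2+\lambda^2\sum_K\mathcal B_K .
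\end{aligned}
$$
With $d=1+\mathcal D$, we shall prove
$$
|\mathcal R|\lesssim d^{15/16}. \tag{3.1}
$$

*Step 2. Bounds for $Z$.* The formula for $Z$ and (2.3) give
$$
\|I\|_4+\|Z\|_4\lesssim d^{1/4},\qquad\|\Delta_KZ\|_2\lesssim K^{-1}d^{1/2}. \tag{3.2}
$$
By interpolation,
$$
\|\Delta_KZ\|_{16/7}\lesssim K^{-3/4}d^{7/16},\qquad\|\Delta_KI\|_3\lesssim K^{-1/3}d^{1/3}. \tag{3.3}
$$

*Step 3. The first three terms of $\mathcal R$.* The double contractions in $\mathcal Q_t\dot{\mathsf C}_t\mathcal W_t$ add up to $(4+2)(G_t^2\partial_tG_t)*X_t=2(\partial_tG_t^3)*X_t$. So the first chaos component of $\Xi$ is obtained from $X$ by the multiplier
$$
b+\beta_1(0)+\sum_{K\ge2}\big(\beta_K(0)-\beta_K(n)\mathbf 1_{|n|_\infty\le K/2}\big)=O(\log(2+|n|)).
$$
By Lemma 2.1 b), the higher components coming from $\mathcal I_K$ have density $\lesssim K^{-2+\varepsilon}\mathbf 1_{|n|\lesssim K}$. Thus $\|\Delta_J\Xi\|_2\lesssim J^{1/2+\varepsilon}$, and $|\langle\Xi,Z\rangle|\lesssim d^{1/2}$.

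By (2.3) and (3.3), the $K$-th summand of the second term is $\lesssim K\cdot K^{-3/4}K^{-1/2}d^{7/8}$. This is summable.

For the third term, the frequency supports give
$$
\langle X,|I|^2I\rangle=\sum_J\big\langle\Delta_JX,\ |I|^2I-|\Pi_{J/8}I|^2\Pi_{J/8}I\big\rangle .
$$
The difference on the right is a sum of three products $f_1f_2\,(1-\Pi_{J/8})I$ with $f_i\in\{I,\Pi_{J/8}I\}$, up to conjugations. The part $Z$ of the last factor contributes
$$
\lesssim\|\Delta_JX\|_{16}\|(1-\Pi_{J/8})Z\|_{16/7}\|I\|_4^2\lesssim J^{-1/4}d^{15/16}.
$$
The part $\mathbb Y$ gives pairings of $f_1f_2$ with $\Psi=\Delta_JX\cdot\Delta_K\mathbb Y$, where $K\ge J/4$. By (2.4), $\|\Delta_M\Psi\|_{12/5}\lesssim MK^{-1+\varepsilon}$, and only $M\lesssim K$ occurs. In the pairing with $\Delta_M\Psi$, we may subtract $\Pi_{M/4}f_1\cdot\Pi_{M/4}f_2$ from $f_1f_2$. The difference has $\|\cdot\|_{12/7}$-norm $\lesssim M^{-1/3}d^{7/12}$. Summing over $M$ gives $K^{-1/3+\varepsilon}d^{7/12}$, which is summable over $J$ and $K\ge J/4$.

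*Step 4. The terms $\mathcal B_K$.* By (2.3), $|\langle\dot{\mathsf C}_t\mathcal Q_tf_1,\mathcal Q_tf_2\rangle|\lesssim\|f_1\|_3\|f_2\|_3$. Hence $|\mathcal B_K|\lesssim d^{1/2}$, and it suffices to consider large $K$. Put $\rho=K^{1/4}$ and $h=S_\rho I$. By (3.3), replacing $I$ and $I_t^\flat$ by $h$ changes $\mathcal B_K$ by $O(\rho^{-1/3}d^{2/3})$.

Let $q$ be one of the coefficients $q_1=\,:\!|X_t|^2\!:$ and $q_2=X_t^2$. Let $q^\partial$ be its part with frequencies for which $|k|_\infty$ lies within $2\rho$ of $K/2$ or of $K$. Then $\|q^\partial\|_4\lesssim(K\rho)^{1/2}$ and
$$
\Delta_K(qh)-(\Delta_Kq)h=\Delta_K(q^\partial h)-(\Delta_Kq^\partial)h .
$$
Moreover, $\dot{\mathsf C}_t=a(D)\Delta_K$ with a smooth multiplier whose kernel satisfies $\int|\mathsf k|\lesssim K^{-2}$ and $\int|x||\mathsf k|\lesssim K^{-3}$. Since $\|h(\cdot-y)-h\|_4\lesssim|y|\rho\|I\|_4$, we infer
$$
\|\dot{\mathsf C}_t(qh)-(\dot{\mathsf C}_tq)h\|_2\lesssim\big(K^{-3/2}\rho^{1/2}+K^{-2}\rho\big)d^{1/4}.
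$$
The same holds with $\bar h$. Up to an error $O((\rho/K)^{1/2}d^{1/2})$, the quantity $\langle\dot{\mathsf C}_t\mathcal Q_th,\mathcal Q_th\rangle$ is therefore the real part of the mean over space and probability of
$$
(4q_1\dot{\mathsf C}_tq_1+\bar q_2\dot{\mathsf C}_tq_2)|h|^2+2\bar q_2(\dot{\mathsf C}_tq_1)h^2+2q_1(\dot{\mathsf C}_tq_2)\bar h^2 .
$$
Only frequencies $\lesssim\rho$ of the three coefficients enter. By Lemma 2.1 a), replacing the coefficients by their expectations costs $O(\rho K^{-1+\varepsilon}d^{1/2})$. These expectations are $6\int_\Lambda G_t^2\partial_tG_t$, $0$ and $0$. The first one integrates over $\mathcal I_K$ to $\beta_K(0)$. Hence $|\mathcal B_K|\lesssim K^{-1/12}d^{2/3}$, and (3.1) follows.

*Step 5. A competitor.* We define a drift block by block through
$$
\dot I_t=-\lambda\dot{\mathsf C}_t\big(\mathcal W_t+\mathbf 1_{\{q_t\le K^{5/4}\}}\mathcal Q_tI_t^\flat\big),\qquad t\in\mathcal I_K,
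$$
where the indicator acts pointwise in space. Then
$$
\|\Pi_KI\|_4\le(1+CK^{-3/4})\|\Pi_{K/2}I\|_4+CK^{-1/2},
$$
so that $\sup_K\|\Pi_KI\|_4\lesssim1$. Furthermore,
$$
\|\mathsf C^{-1/2}\xi_t\|_2\lesssim K^{-1}\|q_t\mathbf 1_{\{q_t>K^{5/4}\}}\|_4\le K^{-9/4}\|q_t\|_8^2\lesssim K^{-1/4}.
$$
Thus $\mathcal D\lesssim1$ for this drift, and (3.1) gives $\mathcal J\le\mathfrak c+C$. The optimal drift therefore satisfies $\mathcal D\le C(1+\mathcal D)^{15/16}$. So $\mathcal D\lesssim1$ for it as well, and (3.2) proves the assertion. ∎

From now on, fixed time estimates use this representation of $u$. We write $Y=u-X=-\lambda\mathbb Y+Z$. Then
$$
\|Y\|_4\lesssim1,\qquad\|\Delta_JY\|_{8/3}\lesssim J^{-1/2},\qquad\|S_Ku\|_4\lesssim K^{1/2},\qquad\|S_Ku\|_2=\sigma_K^{1/2}+O(1). \tag{3.4}
$$

**Lemma 3.2.** *For all $K$ and all $M\le2N$,*
$$
\big\|S_K\big(F_M(u)-\lambda\mathcal W^M(X)-\lambda(\mathcal W^M)'(X)\Pi_KY\big)\big\|_{4/3}\lesssim K^{1/2}M^\varepsilon .
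$$
*Moreover, $\|S_K\mathcal W^M(X)\|_p\lesssim K^{3/2}M^\varepsilon$ for $p<\infty$. If $h$ has frequency $\lesssim K$ and $1\le p<p_1\le4$, then $\|S_K(\mathcal W^M)'(X)h\|_p\lesssim K\|h\|_{p_1}$. In particular,*
$$
\|S_\rho F_M(u)\|_{4/3}\lesssim\rho^{3/2}M^\varepsilon,\qquad\rho\ge1. \tag{3.5}
$$

*Proof.* The two auxiliary bounds follow from the densities $\gamma_3$ and $\gamma_2$. For the second one, note that only frequencies $\lesssim K$ of the coefficients of $(\mathcal W^M)'(X)$ enter.

Now expand $F_M(X+Y)$. For $K<J\lesssim M$, the same observation gives
$$
\|S_K(\mathcal W^M)'(X)\Delta_JZ\|_{4/3}\lesssim J\|\Delta_JZ\|_2\lesssim1 .
$$
By Lemma 2.1 b), $(\mathcal W^M)'(X)\Delta_J\mathbb Y$ has density $\lesssim J^{-2}\log(2M)+\langle n\rangle^{-2}$. Its contribution is therefore $O(K^{1/2}M^\varepsilon)$.

The terms quadratic in $Y$ are sums of products of blocks $\Delta_{J_1}S_MX$, $\Delta_{J_2}S_MY$, $\Delta_{J_3}S_MY$ with $J_2\ge J_3$. Such a product is annihilated by $S_K$ unless $J_1\lesssim\max(K,J_2)$. In that case, Hölder's inequality with exponents $8,\frac83,4$ bounds it by $J_1^{1/2}J_2^{-1/2}\lesssim K^{1/2}$. Each dyadic sum has $O(\log 2M)$ terms.

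The term cubic in $Y$ is bounded by $\|Y\|_4^3$. Finally, the term with $b_M$ is $O(K^{1/2}\log 2M)$. ∎

**Remark 3.3.** The loss in $M$ cannot be removed from a mean square bound for the nonlinearity. Let $\varphi$ be a fixed function on $\Lambda$ with $S_N\varphi=\varphi$. Integration by parts in $\mu_{N,L}$ gives
$$
\mathbb E|(Au+F(u),\varphi)|^2=(A\varphi,\varphi)+\big(2\lambda(\|u\|_2^2-\sigma_*)+\lambda^2b_*\big)(\varphi,\varphi).
$$
Here $\|u\|_2^2-\sigma_*=2\langle X,Z\rangle+\|Y\|_2^2=O(1)$, whereas $b_*\to\infty$ as $N\to\infty$.

## 4. About time averages of the nonlinearity

We show that $D_K(u(t))$ becomes small after integration in time. Fix
$$
\eta=\tfrac1{100},\qquad\delta=\tfrac\eta{100},\qquad\tau=K^{-2+\eta},\qquad\ell=\ell(K)=K^{\eta/200},\qquad B=K^{1/2+\eta}.
$$
We assume $K_0\le K\le N$ with a large absolute constant $K_0$. By (2.2), for $0\le r\le\tau$ and $K'\in\{K,2K\}$, the operator $S_{K'}U_r$ has norm $\lesssim K^{2\eta}$ for every $p$. It is also an admissible factor in Lemma 2.3 if $M\ge K$.

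Define
$$
\Theta=S_\ell(\mathcal W^{2K}-\mathcal W^K),\qquad\overline\Theta(w)=\frac1\tau\int_0^\tau\Theta(U_rw)\,dr,\qquad R(w)=\int_0^\tau\Big(1-\frac r\tau\Big)\Theta(U_rw)\,dr .
$$
Let $g_0(z)=|z|^2z$ and $g(z)=s(|z|^2/B^2)g_0(z)$. Then $|g^{(j)}|\lesssim B^{3-j}$ for $j\le3$. We write $\widetilde\Theta$ and $\widetilde R$ for the maps obtained from $\Theta$ and $R$ when $g_0$ is replaced by $g$. Integration by parts in $r$ gives
$$
\widetilde R'(w)[-iAw]=-\widetilde\Theta(w)+\frac1\tau\int_0^\tau\widetilde\Theta(U_rw)\,dr .
$$
Hence, for any $M\le2N$, solutions of (2.1) satisfy
$$
S_\ell D_K(u)=-\lambda\frac d{dt}\widetilde R(u)+\mathcal E(u)+\lambda\widetilde R'(u)\big[-iS_N(F-F_M)(u)\big], \tag{4.1}
$$
where
$$
\mathcal E(u)=\lambda(\Theta-\widetilde\Theta)(u)+\frac\lambda\tau\int_0^\tau\widetilde\Theta(U_ru)\,dr+\lambda\widetilde R'(u)[-iS_NF_M(u)]+\lambda^2(b_{2K}-b_K)S_\ell u .
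$$

To measure the oscillation, put
$$
\kappa=\prod_{i=1}^3s_{2K}(k_i)-\prod_{i=1}^3s_K(k_i),\qquad\Omega=\langle k_1\rangle^2-\langle k_2\rangle^2+\langle k_3\rangle^2,\qquad\chi(x)=\int_0^1e^{-ixy}dy .
$$

**Lemma 4.1.** *We have*
$$
\mathcal O:=\sup_{|n|\le2\ell}\int_{k_1-k_2+k_3=n}\kappa\,|\chi(\tau\Omega)|\prod_{i=1}^3\langle k_i\rangle^{-2}\lesssim K^{-\eta/8}.
$$

*Proof.* On the support of $\kappa$, all $|k_i|$ are at most $4K$ and the two largest are $\gtrsim K$. Put $\theta=\eta/8$. The region $\min|k_i|\le K^{1-\theta}$ contributes $\lesssim K^{-4}K^3K^{1-\theta}=K^{-\theta}$.

In the remaining region, the weight is $\lesssim K^{-6+2\theta}$ and $|k_1-n|\gtrsim K^{1-\theta}$. We have
$$
\Omega=\langle n\rangle^2-2(k_1-n)\cdot(k_3-n).
$$
For fixed $k_1$, the condition $|\Omega|\le K^{2-\eta/2}$ therefore confines $k_3$ to a slab of measure $\lesssim K^2(1+K^{1+\theta-\eta/2})$. Outside this slab, $|\chi(\tau\Omega)|\lesssim K^{-\eta/2}$. So the remaining region contributes $\lesssim K^{2\theta-1}+K^{3\theta-\eta/2}\lesssim K^{-\theta}$. ∎

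**Proposition 4.2.** *Let $4K\le M\le2N$ or $M=2N$. If $u$ has law $\mu_{N,L}$, then $\|\mathcal E(u)\|_1\lesssim K^{-2\delta}M^\varepsilon$.*

*Proof.* For $K'\in\{K,2K\}$ and $r\in[0,\tau]$, put $x=S_{K'}U_rX$ and $y=S_{K'}U_rY$. Then $x$ is Gaussian with variance $\sigma_{K'}\lesssim K$, and $\|y\|_4\lesssim K^{2\eta}$. The event $|x|>B/2$ has probability smaller than every negative power of $K$. We also put $\rho=K^{1/4}$.

*Step 1. The large field cutoff.* We have
$$
|(g-g_0)(x+y)|\lesssim|x|^3\mathbf 1_{|x|>B/2}+B^{-1}|y|^4 .
$$
Thus $\|(\Theta-\widetilde\Theta)(U_ru)\|_1\lesssim K^{-1/2+7\eta}$. Up to an error of this size, the first two terms of $\mathcal E(u)$ equal $\lambda\overline\Theta(u)$.

*Step 2. The average.* We claim that $\|\overline\Theta(u)\|_1\lesssim K^{-2\delta}M^\varepsilon$, and we expand $\overline\Theta(X+Y)$ in powers of $Y$. The field $\overline\Theta(X)$ is a cubic Wick polynomial with kernel $s_\ell(n)\kappa\chi(\tau\Omega)$. Therefore
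$$
\|\overline\Theta(X)\|_2^2+\sum_{\zeta\in\{1,i\}}\int_k\langle k\rangle^{-2}\,\mathbb E|\overline\Theta'(X)(\zeta e_k)(0)|^2\lesssim\ell^3\mathcal O .
$$
Lemma 2.3, applied to $\overline\Theta'(X)S_{2J}$, gives
$$
\|\overline\Theta'(X)\Delta_Jf\|_1\lesssim\big(M^\varepsilon J\ell^{3/2}\mathcal O^{1/2}+M^{-10}\big)\|\Delta_Jf\|_2 .
$$
Only $J\le4K$ occurs. We use this bound for all blocks of $Z$, and for the blocks of $\mathbb Y$ with $J\le K^{\eta/16}$. Their total contribution is
$$
\lesssim M^\varepsilon K^{\eta/32}\ell^{3/2}K^{-\eta/16}\le K^{-2\delta}M^\varepsilon .
$$

Next let $J>K^{\eta/16}$. By Lemma 2.1 b), the components of order three and five of $\overline\Theta'(X)\Delta_J\mathbb Y$ have norm $\lesssim\ell^{3/2}J^{-1}K^\varepsilon$. In the first chaos component, the two contractions and the factor $\mathsf C$ in $\mathbb Y$ produce a weight $\lesssim\prod\langle k_i\rangle^{-2}$. So its kernel is $O(\mathcal O)$ and its norm is $\lesssim\ell^{1/2}\mathcal O$. Both bounds are acceptable.

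It remains to treat the terms of $\Theta(U_r(X+Y))$ of order two and three in $Y$. We telescope the difference in $\Theta$, so that in each product one factor carries $S_{2K}-S_K$. The cubic terms are then $\lesssim K^{-1/2}K^{4\eta}$, by Hölder's inequality with exponents $2,4,4$.

A quadratic term has the form $S_\ell(x_0y_1y_2)$, where $x_0$ is a leg of frequency $\lesssim K$ and $y_1,y_2$ are multipliers of $Y$, up to conjugations. It vanishes if both $y_i$ are replaced by $\Pi_{K/8}y_i$. We may thus assume that $y_1$ carries $1-\Pi_{K/8}$.

The part $Z$ of $y_1$ contributes $\lesssim K^{1/2}K^{-1}K^{2\eta}$. For the part $\mathbb Y$, the product $\Psi$ with $x_0$ satisfies (2.4). Hence
$$
\|S_\ell(\Psi y_2)\|_1\lesssim\|\Psi\|_2\|(1-S_\rho)y_2\|_2+\|S_{4\rho}\Psi\|_2\|y_2\|_2\lesssim K^\varepsilon\big(\rho^{-1/2}+\rho K^{-1}\big).
$$
This proves the claim.

*Step 3. Reduction to Gaussian terms.* The map $\widetilde R'(u)[f]$ depends only on $S_{4K}f$. Put $Y^\flat=\Pi_{4K}Y$. By Lemma 3.2, $-iS_{K'}U_rS_NF_M(u)=f_3+f_2+f_1$, where
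$$
f_3=-i\lambda S_{K'}U_rS_N\mathcal W^M(X),\qquad f_2=-i\lambda S_{K'}U_rS_N(\mathcal W^M)'(X)Y^\flat,
$$
$$
\|f_3\|_2\lesssim K^{3/2}M^\varepsilon,\qquad\|f_2\|_2\lesssim K,\qquad\|f_1\|_{4/3}\lesssim K^{1/2+2\eta}M^\varepsilon .
$$
Taylor's formula and the bounds on $g$ give
$$
\begin{aligned}
\big(g'(x+y)-2\sigma_{K'}\big)(f_3+f_2+f_1)={}&\big(g'(x)-2\sigma_{K'}\big)(f_3+f_2)+g''(x)[y,f_3]\\&+O\big(|y|^2|f_3|+B|y||f_2|+B^2|f_1|\big).
\end{aligned}
$$
The remainder has $\|\cdot\|_1$-norm $\lesssim K^{3/2+4\eta}M^\varepsilon$. In the main terms, we may replace $g$ by $g_0$ with a negligible error. Define the quintic polynomial
$$
\Phi(w)=R'(w)[-iS_N\mathcal W^M(w)].
$$
Integration in $r$ yields
$$
\big\|\widetilde R'(u)[-iS_NF_M(u)]-\lambda\Phi(X)-\lambda\Phi'(X)Y^\flat\big\|_1\lesssim K^{-1/2+5\eta}M^\varepsilon. \tag{4.2}
$$

*Step 4. Fluctuations of the quintic term.* Put $\mathcal M=\mathbb E\Phi'(X)$. This deterministic operator commutes with translations. By Gaussian integration by parts, $\mathcal MX$ is the first chaos component of $\Phi(X)$. Lemma 2.1 b) therefore gives
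$$
\|\Phi(X)-\mathcal MX\|_2\lesssim\tau\ell^{3/2}KM^\varepsilon .
$$
We have
$$
\Phi'(X)h=R''(X)[h,-iS_N\mathcal W^M(X)]+R'(X)[-iS_N(\mathcal W^M)'(X)h]. \tag{4.3}
$$
If $h$ has frequency $\lesssim K$, Lemma 3.2 and Hölder's inequality give $\|\Phi'(X)h\|_1\lesssim\tau K^{2+2\eta}M^\varepsilon\|h\|_2$. Consequently,
$$
\|\Phi'(X)(1-S_\rho)Y^\flat\|_1\lesssim K^{-1/8+3\eta}M^\varepsilon .
$$

For $h=\zeta e_k$, the two terms in (4.3) are $S_\ell$ applied to integrals in $r$ of fields $e_{\pm k}\Psi$. Here $\Psi$ is as in Lemma 2.1 a), with $(j,j')=(1,3)$ or $(2,2)$. Hence
$$
[(\Phi'(X)-\mathcal M)S_\rho]\lesssim\rho^{3/2}\,\tau\ell^{3/2}KM^\varepsilon\lesssim K^{-1/2}M^\varepsilon .
$$
The output of $\mathcal M$ has frequencies $|n|\le2\ell$, so $\mathcal MS_\rho=\mathcal M$. Lemma 2.3 now gives
$$
\|\Phi(X)+\Phi'(X)Y^\flat-\mathcal Mu\|_1\lesssim K^{-1/8+3\eta}M^\varepsilon. \tag{4.4}
$$

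*Step 5. Cancellation with the counterterm.* The first term in (4.3) has mean zero, since it pairs a first with a third chaos.

For the second term, let $h=\zeta e_n$ with $|n|\le2\ell$, and put $\psi=-iS_{K'}U_rS_N(\mathcal W^M)'(X)h$. We need the mean of $2:\!|x|^2\!:\psi+x^2\bar\psi$. By the choice of $M$, we have $s_M=1$ on the support of $s_{K'}c$. Wick's theorem shows that this mean is $h$ times
$$
\int_{k_1-k_2+k_3=n}e^{-ir\Omega}\Big(-4i\,c(k_1)c(k_2)s_N(k_3)+2i\,c(k_1)s_N(k_2)c(k_3)\Big)\prod_{i=1}^3s_{K'}(k_i).
$$
We insert $s_N(k)=\langle k\rangle^2c(k)$ and symmetrize in $k_1$ and $k_3$. The bracket becomes $-2i\Omega\prod c(k_i)$. Moreover,
$$
\int_0^\tau\Big(1-\frac r\tau\Big)(-i\Omega)e^{-ir\Omega}\,dr=\chi(\tau\Omega)-1 .
$$
Thus $\mathcal M$ is the multiplier
$$
2s_\ell(n)\int_{k_1-k_2+k_3=n}\kappa\,\big(\chi(\tau\Omega)-1\big)\prod_{i=1}^3c(k_i)=s_\ell(n)\big(-\beta(n)+O(\mathcal O)\big),
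$$
where $\beta$ belongs to the second pair in Lemma 2.2. Since $\beta(0)=b_{2K}-b_K$, that lemma gives
$$
\|\mathcal Mu+(b_{2K}-b_K)S_\ell u\|_2\lesssim(\ell K^{-1}+\mathcal O)\,\ell^{1/2}\lesssim K^{-2\delta}.
$$
Together with Steps 1 and 2, (4.2) and (4.4), this proves the proposition. ∎

From now on, $u(t)$ denotes the solution of (2.1) with initial law $\mu_{N,L}$. It is stationary in time and space.

**Proposition 4.3.** *For all $K\le N$,*
$$
a_K:=\sup_{0\le t\le1}\Big\|\int_0^tS_{\ell(K)}D_K(u(r))\,dr\Big\|_1\lesssim K^{-\delta}.
$$

*Proof.* Let $\mathfrak a=1+\max_{K\le N}K^\delta a_K$, which is finite by (3.5). Fix $K\ge K_0$ and choose $M=\min(2N,K^{50/\delta})$ in (4.1).

The boundary terms satisfy $\|\widetilde R(u)\|_1\lesssim\tau B^3\le K^{-\delta}$. By stationarity and Proposition 4.2, the integral of $\mathcal E(u)$ is $O(K^{-\delta})$. It remains to treat the last term of (4.1), in which $F-F_M=\sum_{M\le J\le N}D_J$. For these $J$ we have $\ell(J)\ge8K$, and so $S_{4K}=S_{4K}S_{\ell(J)}$.

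*Step 1. Continuity of the low frequencies.* Write $F=F_J+\sum_{J\le J'\le N}D_{J'}$ in (2.1). By (3.4), (3.5) and the definition of $\mathfrak a$,
$$
\|S_{4K}(u(t)-u(t'))\|_1\lesssim K^3J^\varepsilon|t-t'|+\mathfrak aJ^{-\delta},\qquad|t-t'|\le1. \tag{4.5}
$$

*Step 2. Freezing the coefficient.* We have $|g'|\lesssim B^2$ and $|g'(z)-g'(z')|\lesssim B^{7/4}|z-z'|^{1/4}$. Since $\tau B^2K^{4\eta}\le1$, it follows that
$$
\|\widetilde R'(w)f\|_1\lesssim\|S_{4K}f\|_1,\qquad
\|(\widetilde R'(w)-\widetilde R'(w'))f\|_1\lesssim\|S_{4K}(w-w')\|_1^{1/4}\|S_{4K}f\|_{4/3}.
$$
Divide $[0,t]$ into $\lceil J^{\delta/2}\rceil$ equal intervals. On each of them, replace $\widetilde R'(u(r))$ by its value at the left endpoint.

By stationarity, the frozen integrals add up to $O(J^{\delta/2}\mathfrak aJ^{-\delta})$. By (4.5) and (3.5), the error of the replacement is
$$
\lesssim\big(K^3J^{\varepsilon-\delta/2}+\mathfrak aJ^{-\delta}\big)^{1/4}K^{3/2}J^\varepsilon .
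$$
Therefore
$$
\Big\|\int_0^t\widetilde R'(u(r))[-iS_ND_J(u(r))]\,dr\Big\|_1\lesssim\mathfrak aK^3J^{-\delta/10}.
$$

*Step 3. Absorption.* If $M=2N$, the sum over $J$ is empty. Otherwise it is $\lesssim\mathfrak aK^3M^{-\delta/10}=\mathfrak aK^{-2}$. We have shown that
$$
K^\delta a_K\le C+C\mathfrak aK^{-1},\qquad K\ge K_0 .
$$
For $K\le\max(K_0,2C)$, the quantity $K^\delta a_K$ is bounded by (3.5). Hence $\mathfrak a\le C'+\mathfrak a/2$, with $C'$ independent of $N$ and $L$. ∎

## 5. Passing to the limit in cutoff and volume

Put $\Gamma_K(t)=\int_0^tF_K(u(r))\,dr$, $\Gamma_*=\Gamma_{2N}$ and $p=40/31$. For $T>0$, let $\mathcal C_T=C^{1/10}([-T,T];\mathcal X_5)$.

**Lemma 5.1.** *The processes $u$ and $\Gamma_*$ are bounded in $L^p(\mathbb P;\mathcal C_T)$, uniformly in $N$ and $L$. For $K\le2N$,*
$$
\|\Gamma_*-\Gamma_K\|_{L^p(\mathbb P;\mathcal C_T)}\lesssim_TK^{-\delta/20}. \tag{5.1}
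$$

*Proof.* Let $K\le N$ and $|t-t'|\le1$, and put $f=\int_{t'}^tD_K(u(r))\,dr$. By (3.5),
$$
\|S_Jf\|_{4/3}\lesssim|t-t'|J^{3/2}K^\varepsilon .
$$
We also have $\|S_Jf\|_1\lesssim J^4K^{-\delta}$. For $2J\le\ell(K)$ this follows from Proposition 4.3. Otherwise $K^\delta=\ell(K)^2\lesssim J^2$, and it follows from the preceding bound. Interpolation with weights $9/10$ and $1/10$ gives
$$
\|S_Jf\|_p\lesssim J^4|t-t'|^{9/10}K^{-\delta/20}.
$$

The law of $f$ is translation invariant, so $\|f\|_{L^p(\mathbb P;\mathcal X_5)}\lesssim\sum_JJ^{-5}\|S_Jf\|_p$. Since $9/10-1/p=1/8>1/10$, Kolmogorov's criterion bounds $\Gamma_{2K}-\Gamma_K$ in $L^p(\mathbb P;\mathcal C_T)$ by $C_TK^{-\delta/20}$. Summation gives (5.1).

In the same way, (3.5) and (3.4) bound $\Gamma_1$, $u(0)$ and $\int_0^tAu\,dr$. The operators $S_N$ are uniformly bounded on $\mathcal X_5$. The identity
$$
u(t)=u(0)-i\int_0^tAu(r)\,dr-iS_N\Gamma_*(t) \tag{5.2}
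$$
completes the proof. ∎

*Proof of Theorem 1.1.* *Step 1. Compactness.* Lemma 5.1, the compact embedding $\mathcal X_5\hookrightarrow\mathcal X$ and the Arzelà–Ascoli theorem show that the laws of $(u,\Gamma_*)$ are tight in $C(\mathbb R;\mathcal X)^2$. In particular, $(\mu_{N,L})$ is tight in $\mathcal X$.

Let $\mu_{N_j,L_j}\to\mu$ with $N_j,L_j\to\infty$. By the theorems of Prokhorov and Skorokhod, along a subsequence there are copies $(v_j,\Gamma^j)$ of the corresponding pairs which converge almost surely to a pair $(v,\Gamma)$. Translations in time and space act continuously on $C(\mathbb R;\mathcal X)$, so a) follows.

For $\varphi\in\mathcal S(\mathbb R^3)$, we have $S_{N_j}\varphi\to\varphi$ in $\mathcal S(\mathbb R^3)$. Thus (5.2) passes to the limit. Almost surely,
$$
v(t)=v(0)-i\int_0^tAv(r)\,dr-i\Gamma(t)\qquad\text{for all }t\in\mathbb R. \tag{5.3}
$$

*Step 2. Identification of $\Gamma$.* Fix $K$. Since $\sup_x\langle x\rangle^{-6}|S_Kf(x)|\lesssim_K\|f\|_{\mathcal X}$, we have $S_Kv_j\to S_Kv$ with this weight, locally uniformly in time. The constants $\sigma_K$ and $b_K$ converge as well. Therefore, for all $J$, $t$ and $x$,
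$$
S_J\Big(\int_0^tF_K(v_j(r))\,dr-\Gamma^j(t)\Big)(x)\longrightarrow S_J\Big(\int_0^tF_K^\infty(v(r))\,dr-\Gamma(t)\Big)(x),
$$
where $F_K$ on the left is formed with $N_j$ and $L_j$. Fatou's lemma and (5.1) prove b) with $\delta_0=\delta/20$.

The bound in b) is summable over dyadic $K$. So the convergence holds almost surely, locally uniformly in time. Together with (5.3), this gives c).

*Step 3. The remaining assertions.* By (3.4), the fourth moments of $S_Kv_j(t,x)$ are bounded in $j$. Its second moments therefore converge, and
$$
\big(\mathbb E|S_Kv(t,x)|^2\big)^{1/2}=(\sigma_K^\infty)^{1/2}+O(1).
$$
As $\sigma_K^\infty\to\infty$, this proves d).

Finally, we disintegrate the law of $v$ with respect to $v(0)$. For $\mu$-almost every initial value, the conditional law is concentrated on paths that start at this value and satisfy c). ∎
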